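# Overconvergent modular forms on arbitrary Shimura varieties, and the slope conjecture of Boxer and Pilloni

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every Shimura datum, including the exceptional ones, and every prime at which the group is quasi-split, we construct $p$-adic families of overconvergent modular forms and an equidimensional cuspidal eigenvariety, and we prove classicality in small slope. We also prove the slope bound for overconvergent coherent cohomology conjectured by Boxer and Pilloni. Along the way we show that the Hodge–Tate period map of every Shimura variety is affine, at every prime.

## 1. Introduction

### 1.1. Previous results

Andreatta, Iovita and Pilloni [AIP] constructed families of overconvergent Siegel cusp forms. Brasca [Br1] and Hernandez [Her] treated PEL cases. For Hodge type data with $p>2$, hyperspecial level and dense ordinary locus, Brasca [Br2] constructed the sheaves, the Hecke action and a compact operator. He obtained the full eigenvariety only for proper varieties, and proved no classicality theorem.

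The most general results I know are those of Boxer and Pilloni [BP1]. They construct families and eigenvarieties, and prove classicality, for data of **abelian type** with $G_{\mathbb Q_p}$ quasi-split. Two restrictions remain.

* Their vanishing theorems use the affineness of the Hodge–Tate period map, which is deduced from the Siegel case [S3]. The period map exists for all data [DLLZ2, BP1, RC]. Perfectoidness at infinite level is known for pre-abelian type [HJ] and pointwise in general [He]. The preprint [Pa] treats proper varieties at large primes.
* Their expected slope bound [BP1, Conj. 5.9.2] is known for proper varieties and interior cohomology [BP1], and for Siegel varieties [BP2, Cor. 6.2.10]. In general they prove a weaker bound, which gives classicality of non-cuspidal forms only in "strongly small slope".

We remove both restrictions. (The eigenvarieties of Emerton, Urban and Hansen exist for general groups. They come from Betti cohomology and do not provide sheaves of modular forms.)

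### 1.2. Results

Let $(G,\mathsf X)$ be **any** Shimura datum, of dimension $d$. Let $p$ be any prime and $K^p$ a neat tame level. Let $F/\mathbb Q_p$ be a finite extension that contains the reflex field and splits $G$; we enlarge it freely. Let $\varpi$ be a uniformizer and normalize $v(p)=1$. We identify varieties over $F$ with their adic spaces.

At level $K^pK_p$, let $X^*$ be the minimal compactification. Let $X$ be a smooth projective toroidal compactification with strict normal crossings boundary $D$. Let $P=MU_P$ be the parabolic attached to the Hodge cocharacter $\mu$, so that the Hodge–Tate map has target $\mathrm{Fl}=P\backslash G$. A $K_p$-stable open $\Omega\subset\mathrm{Fl}$ determines an open $X(\Omega)\subset X$ (see §2).

**Theorem A.** *Let $\xi_0,\dots,\xi_r$ be sections, without common zero, of a positive power of the anticanonical bundle of $\mathrm{Fl}$. Suppose $K_p$ stabilizes $\Omega=\{|\xi_i|\le|\xi_0|\text{ for all }i\}$. Then $X(\Omega)$ is the preimage of an affinoid open of $X^*$.*

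For the other theorems, assume that $G_{\mathbb Q_p}$ is quasi-split. This holds for almost all $p$. We use the following notation.

* $B=TN$ is a Borel subgroup over $\mathbb Q_p$, with opposite unipotent group $\bar N$. We arrange that $T_F$ is split, $T_F\subset M$ and $B_F\subset P$. Put $B_M=B\cap M=TN_M$.
* We fix a Chevalley model of $(G,B,T)$ over $\mathcal O_F$. For rational $r\ge0$, the symbols $\mathbf G_r,\mathbf T_r,\bar{\mathbf N}_r,\dots$ denote the affinoid groups of integral points congruent to $1$ modulo $p^r$.
* $W$ and $W_M$ are the Weyl groups, $w_{0,M}$ is the longest element of $W_M$, and ${}^MW$ is the set of minimal representatives of $W_M\backslash W$. The sum of the positive roots is $2\rho$, and the sum of the roots in $U_P$ is $2\rho_{nc}$.
* $T^+$ (resp. $T^{++}$) is the set of $t\in T(\mathbb Q_p)$ with $v(\alpha(t))\ge0$ (resp. $>0$) for all roots $\alpha>0$. The maximal compact subgroup of $T(\mathbb Q_p)$ is $T^0$.
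* $G^c$ is the quotient of $G$ by the smallest central torus that makes the $\mathbb Q$-rank and $\mathbb R$-rank of the centre equal. A superscript $c$ denotes the image in $G^c$.
* $\mathcal W$ is the rigid space of continuous characters of $T^{0,c}$. It has dimension $\dim T^c$.

Let $f:Y\to X$ be the bundle of flag varieties of $M$. It carries line bundles $\mathcal L_\lambda$ for $\lambda\in X^*(T^c)$. For $M$-dominant $\kappa$, the automorphic vector bundle of highest weight $\kappa$ is $\mathcal V_\kappa=Rf_*\mathcal L_{w_{0,M}\kappa}$. Put $\omega^\nu=\mathcal L_{-\nu-2\rho_{nc}}$. Thus $H^0(Y,\omega^\nu)$ is the space of classical forms of weight $-w_{0,M}\nu-2\rho_{nc}$.

At level $K(n)=T^0\cdot(G(\mathbb Q_p)\cap\mathbf G_n)$, with $n\ge1$, the polydisc $\bar{\mathbf N}_0\subset B\backslash G$ determines an open $Y_0\subset Y$. It lies over $X_0=X(P\backslash P\bar{\mathbf N}_0)$, which replaces the strict neighbourhood of the ordinary locus in [Br2].

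**Theorem B.** *Let $\mathcal U=\operatorname{Spa}A$ be a reduced affinoid mapping to $\mathcal W$, with character $\chi$. Let $n$ be large and $\zeta_{p^n}\in F$.*

1. *There is a line bundle $\omega^\chi$ on $Y_0\times\mathcal U$, compatible with base change in $\mathcal U$, whose fibre at an algebraic weight $\nu$ is $\omega^\nu|_{Y_0}$. The prime-to-$p$ Hecke algebra and operators $U_t$ ($t\in T^+$), with $U_tU_{t'}=U_{tt'}$, act on*
$$M_\chi=H^0(Y_0\times\mathcal U,\omega^\chi),\qquad S_\chi=H^0(Y_0\times\mathcal U,\omega^\chi(-D)).$$
*For $t\in T^{++}$ the operator $U_t$ is compact.*
2. *$H^i(Y_0\times\mathcal U,\omega^\chi(-D))=0$ for $i>0$. The Banach $A$-module $S_\chi$ is projective and commutes with base change to reduced affinoids. In particular, specialization to any weight is surjective.*
3. *Let $\nu$ be a dominant algebraic weight and $\theta:T^+\to F^\times$ a character. Suppose that for every simple root $\alpha$ there is $t\in T^+$ with*
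$$v(\theta(t))<(\langle\nu,\alpha^\vee\rangle+1)\,v(\alpha(t)).$$
*Then the generalized $\theta$-eigenspaces of $M_\nu$ and $S_\nu$ equal those of $H^0(Y,\omega^\nu)$ and $H^0(Y,\omega^\nu(-D))$.*
4. *There is an eigenvariety $\mathcal E\to\mathcal W_{\mathbb C_p}$ parametrizing the finite slope eigensystems of the unramified Hecke operators and the $U_t$ on the spaces $S_\chi$. It is equidimensional of dimension $\dim T^c$, and its classical points are Zariski dense.*

For example, this applies at every prime to holomorphic modular forms on Baily's exceptional group of type $E_7$.

Now let $K_p$ be any compact open subgroup of $G(\mathbb Q_p)$ contained in the Iwahori subgroup of $G(\mathcal O_F)$ attached to $B$. For $w\in{}^MW$, consider the Schubert variety $\overline{P\backslash PwB}$ in the special fibre of $\mathrm{Fl}$. Its tube and the tube of its boundary determine opens $X_{\le w}\supset X_{<w}$ of $X$. We write $H^i(V,V';-)$ for cohomology of $V$ with support in $V\setminus V'$.

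**Theorem C.** *Let $\kappa$ be $M$-dominant, $t\in T^{++}$, and $a\in F^\times$ with*
$$v(a)<v\big((w^{-1}w_{0,M}(\kappa+\rho)+\rho)(t)\big).$$
*Then $[K_ptK_p]-a$ is bijective on $H^i(X_{\le w},X_{<w};\mathcal V_\kappa)$ and on $H^i(X_{\le w},X_{<w};\mathcal V_\kappa(-D))$ for all $i$. Consequently [BP1, Conj. 5.9.2] holds.*

Theorem C and the non-cuspidal part of Theorem B(3) are new even for general Hodge type data. As explained in [BP1, §1.3], Theorem C lets one replace "strongly small slope" by "small slope" in the classicality and vanishing theorems for coherent cohomology stated there. We do not prove perfectoidness at infinite level, and we construct families only in degree zero.

### 1.3. Method and credit

Theorem A combines Scholze's construction of formal models from approximate Hodge–Tate coordinates [S3] with Witaszek's semiampleness theorem [Wi]. The reduction of torsors in §5 follows [AIP, CHJ, BP1], and the Bruhat filtration in §6 follows [BP1].

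The main new tool, in §4, is a $p$-complete étale complex whose cohomology sheaves, after inverting $p$, are two copies of $\mathcal F\otimes\Omega^j$. It takes the place of integral models of Shimura varieties. Its use for vanishing is in the spirit of Bhatt's almost Kodaira vanishing theorem (see [LP]). Its use for slopes is suggested by Faltings's Hodge–Tate decomposition.

## 2. Standard inputs

Consider a proper map $g:(Z',D')\to(Z,D)$ of smooth varieties with strict normal crossings divisors. Call it *admissible* if:

* $g^{-1}(D)=D'$ as sets, and $g$ is finite étale over $Z\setminus D$;
* $g^*\Omega^1_Z(\log D)=\Omega^1_{Z'}(\log D')$;
* $R^ig_*\mathcal O=R^ig_*\mathcal O(-D')=0$ for $i>0$.

The trace $g_*\mathcal O\to\mathcal O$ then sends $g_*\mathcal O(-D')$ into $\mathcal O(-D)$.

We use three known facts, valid for all Shimura data.

**(T) Toroidal compactifications** [Pi, Ha]. Let $g\in G(\mathbb A_f)$, and let $K',K$ be neat levels with $g^{-1}K'g\subset K$. For fine enough cone decompositions at level $K'$, right translation by $g$ extends to an admissible map $[g]:X'\to X$.

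**(M) Automorphic bundles** [Ha; Mu, Prop. 3.4]. There is a left $M^c$-torsor $\mathcal M\to X$, compatible with the maps $[g]$. A representation $E$ of $M^c$ gives the bundle of functions $s:\mathcal M\to E$ with $s(mz)=ms(z)$. The representation $\mathfrak g/\mathfrak p$ gives $\Omega_X^1(\log D)$, compatibly with the maps $[g]$. The bundle $\Omega^d_X(\log D)$ is the pullback of an ample line bundle on $X^*$.

**(H) The Hodge–Tate map** [DLLZ2; BP1, §4.4; RC, §4]. Let $X_\infty$ be the limit, as a diamond, of the normalizations of $X$ in the Shimura varieties of level $K^pK'_p$ over $F(\zeta_{p^m})$, for all open $K_p'\subset K_p$ and all $m$. For $Z\to X$ put $Z_\infty=Z\times_XX_\infty$. There are a map $\pi_{HT}:X_\infty\to\mathrm{Fl}$ and an isomorphism of torsors
$$\mathcal M_\infty\cong\pi_{HT}^*(U_P\backslash G^c).$$
They are compatible with the maps $[g]$, where $G(\mathbb Q_p)$ acts on $U_P\backslash G^c$ by right translation and $G(\mathbb A_f^p)$ acts trivially. The group $\mathrm{Gal}(F(\zeta_{p^\infty})/F)$ acts through the cyclotomic character and the central cocharacter $\mu^{\pm1}$ of $M$.

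(The sources use the pro-Kummer-étale site. The maps descend to the diamond, because log affinoid perfectoid covers are v-covers and their saturated fibre products surject onto the ordinary ones.)

The space $|Z|$ is the quotient of $|Z_\infty|$ by $K_p$ and the Galois group. So a stable open of $Z_\infty$ descends to an open of $Z$, and quasi-compactness is preserved. This defines $X(\Omega)$.

**Lemma 2.1.** *Let $Z\to X$ be a smooth morphism of varieties, and let $\sigma$ be a section of $Z_\infty$ near $x\in|X_\infty|$. Then $\sigma(x)$ is a limit of values $\sigma'(x)$, where each $\sigma'$ is a section defined near the image of $x$ at a finite level of the tower.*

*Proof.* Let $\mathcal O_x$ be the colimit of the local rings at the images of $x$, and let $k$ be its residue field. The ring $\mathcal O_x$ is henselian, and $k$ is henselian for its rank one valuation, because both statements hold at each finite level.

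The value $\sigma(x)$ is a Galois-invariant point over the completed algebraic closure of $k$. By Ax–Sen–Tate it lies in $Z_k(\hat k)$. Since $Z_k$ is smooth and $k$ is henselian, $Z_k(k)$ is dense in $Z_k(\hat k)$. Each $k$-point lifts to an $\mathcal O_x$-point by smoothness, and this spreads out at a finite level. ∎

Conditions such as $|\sigma-\sigma'|\le|p|$ are open, and the topology of $|X_\infty|$ is the limit topology. So over a quasi-compact open the lemma gives approximations on a finite affinoid cover at a single finite level.

## 3. Proof of Theorem A

We use the following case of [Wi, Thm. 1.2]: *a line bundle on a proper $\mathcal O_F$-scheme is semiample if it is semiample on the generic and special fibres.*

By (M) and (H), the $s_i=\pi_{HT}^*\xi_i$ are sections over $X_\infty$, without common zero, of a positive power $\mathcal A$ of $\Omega^d_X(\log D)$. By Lemma 2.1 there are a finite Galois level $X'$ of the tower, a finite affinoid cover $(V_a)$ of $X'$, and sections $s_{i,a}\in\mathcal A(V_a)$ with the following property. For each $a$, one of the $s_{i,a}$, denoted $e_a$, generates $\mathcal A|_{V_a}$, and
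$$|s_{i,a}|\le|e_a|,\qquad |s_i-s_{i,a}|\le|p\,e_a|\qquad\text{for all }i.$$
Hence $|e_a|=\max_i|s_i|$, and the ratios $e_a/e_b$ are units of $\mathcal O^+$.

Choose a normal projective flat $\mathcal O_F$-model $\mathfrak X$ of $X'$ in which each $V_a$ is the tube of an open of the special fibre. It is obtained from any projective model by an admissible blow-up and normalization. By normality, power-bounded functions on such tubes are functions on the formal completion of $\mathfrak X$.

The cocycle $e_a/e_b$ therefore defines a line bundle on the formal completion. It algebraizes to a line bundle $\mathfrak A$ on $\mathfrak X$ with generic fibre $\mathcal A$. Modulo $\varpi$, the $s_{i,a}$ glue to sections $\bar s_i$ that generate $\mathfrak A$ on the special fibre $\mathfrak X_s$. Moreover $X'(\Omega)$ is the tube of $\{\bar s_0\ne0\}$.

By (M), $\mathcal A$ is semiample. So $\mathfrak A$ is semiample by Witaszek's theorem. Let
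$$h:\mathfrak X\to\mathfrak X^*=\operatorname{Proj}\bigoplus_mH^0(\mathfrak X,\mathfrak A^m).$$
This map has geometrically connected fibres, and some $\mathfrak A^m$ is the pullback of an ample bundle. The generic fibre of $\mathfrak X^*$ is the minimal compactification $X'^*$, since the latter is normal.

Let $\mathfrak X_s\to Q\to\mathfrak X^*_s$ be the Stein factorization. The second map is a finite universal homeomorphism. The section $\bar s_0^m$ descends to a section of an ample bundle on $Q$, whose non-vanishing locus is affine. The image of this locus in $\mathfrak X_s^*$ is open, and it is affine by Chevalley's theorem. Its tube is an affinoid $\operatorname{Spa}R\subset X'^*$ with preimage $X'(\Omega)$.

This affinoid is stable under the finite group $\Delta$ with $X'^*/\Delta=X^*$. Its image $\operatorname{Spa}R^\Delta$ is the required affinoid. ∎

## 4. An integral structure on coherent cohomology

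Let $Z$ be a smooth projective $F$-variety with a strict normal crossings divisor $D$, and let $\jmath:Z\setminus D\to Z$ be the inclusion. Fix $j\ge0$ and $?\in\{*,!\}$. Put
$$\Omega^j_*=\Omega^j_Z(\log D),\qquad\Omega^j_!=\Omega^j_Z(\log D)(-D).$$
By $\jmath_*$ and $\jmath_!$ we mean the analytifications of the algebraic derived functors on étale sheaves.

A *Banach bundle* on an open $V\subset Z$ is a sheaf $\mathcal F$ that is locally a completed direct sum $\widehat\bigoplus_J\mathcal O$, with continuous transition maps. A *lattice* is an $\mathcal O^+$-subsheaf $\mathcal F^+$ on $V_{\text{ét}}$ that is étale locally $\widehat\bigoplus_J\mathcal O^+$ in some continuous trivialization. Any two lattices are locally commensurable.

Let $\eta:V_{\text{ét}}\to V_{\rm an}$ be the projection, and put $\Lambda=\jmath_?(\mathbb Q_p/\mathbb Z_p(j))[-1]$. Let $\mathcal K^+(\mathcal F^+)$ be the derived $p$-completion of $R\eta_*(\mathcal F^+\otimes_{\mathbb Z}\Lambda)$. Explicitly,
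$$\mathcal K^+(\mathcal F^+)=R\varprojlim_mR\eta_*\big(\mathcal F^+\otimes\jmath_?\mathbb Z/p^m(j)\big).$$
The complex $\mathcal K(\mathcal F)=\mathcal K^+(\mathcal F^+)[1/p]$ does not depend on the lattice. On quasi-compact opens, inverting $p$ commutes with cohomology. It matters that we work over $F$ rather than $\mathbb C_p$: the Tate twist then selects forms of a single degree.

**Proposition 4.1.** *The sheaf $\mathcal H^q\mathcal K(\mathcal F)$ is $\mathcal F\otimes\Omega^j_?$ for $q=j,j+1$, and is zero otherwise. The identification is natural in $\mathcal F$ and compatible with pullback along admissible maps.*

*Proof.* We may take $V=\operatorname{Spa}(R,R^+)$ small, with a toric chart adapted to $D$, and with $\mathcal F^+=\widehat\bigoplus_J\mathcal O^+$.

First let $\mathcal F=\mathcal O$. If $D=\emptyset$, then $R\Gamma(V,\mathcal K)=R\Gamma(V_{\text{proét}},\hat{\mathcal O}(j))$. The Poincaré lemma resolves $\hat{\mathcal O}(j)$ by the sheaves $\mathrm{gr}^{j-k}\mathcal O\mathbb B_{\rm dR}\otimes\Omega^k$. The group $H^q(V,\mathrm{gr}^i\mathcal O\mathbb B_{\rm dR})$ is $R$ if $i=0$ and $q\in\{0,1\}$, and is zero otherwise [S1, Cor. 6.13, Prop. 6.16]. This proves the claim for $D=\emptyset$, on any smooth rigid space.

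For $?=*$, purity [DLLZ1, §§4.5–4.6] identifies $R\Gamma(V,\mathcal K)$ with the pro-Kummer-étale cohomology of $\hat{\mathcal O}(j)$. The same two facts hold with logarithmic poles [DLLZ2, §§2.4, 3.3], and give the claim.

For $?=!$, resolve the extension by zero by constant sheaves on $Z$ and on the intersections of the components $D_a$ of $D$. Apply the case without boundary to each term. The claim follows from the exact sequence
$$0\to\Omega^j_!\to\Omega^j_Z\to\bigoplus_a\Omega^j_{D_a}\to\bigoplus_{a<b}\Omega^j_{D_a\cap D_b}\to\cdots.$$

Now let $J$ be arbitrary, and put $C=R\Gamma(V,\mathcal K^+(\mathcal O^+))$. By the first part there are a finite free $R^+$-module $L$ and a map $L[-j]\oplus L[-j-1]\to C$ that is an isomorphism after inverting $p$. The cohomology groups of its cone are derived $p$-complete and $p$-power torsion. Each is therefore killed by a power of $p$ [Bh].

This property survives derived completed direct sums. Étale cohomology of $V$ commutes with direct sums, so $R\Gamma(V,\mathcal K^+(\mathcal F^+))=\widehat\bigoplus_JC$. Hence the natural map $\mathcal F\otimes\mathcal H^q\mathcal K(\mathcal O)\to\mathcal H^q\mathcal K(\mathcal F)$ is an isomorphism. ∎

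For opens $V'\subset V$, write $H^i=H^i(V,V';\mathcal F\otimes\Omega^j_?)$ and $\mathbb H^q=H^q(V,V';\mathcal K(\mathcal F))$. The truncation triangle of $\mathcal K(\mathcal F)$ gives an exact sequence
$$\cdots\to\mathbb H^{i+j-1}\to H^{i-2}\to H^i\to\mathbb H^{i+j}\to H^{i-1}\to\cdots.\tag{4.1}$$

### 4.1. Grauert–Riemenschneider vanishing for Banach bundles

**Theorem 4.2.** *Let $\dim Z=d$ and let $V\subset Z$ be open. Let $\pi:V\to V^*$ be a proper map to an affinoid of dimension $d$. Suppose there is a Zariski closed $\partial\subset V^*$ with $\pi^{-1}(\partial)=V\cap D$, outside which $\pi$ is an isomorphism. Let $\mathcal F$ be a Banach bundle on $V$ with a lattice such that $\mathcal F^+/p\cong\bigoplus_J\mathcal O^+/p$. Then*
$$H^i(V,\mathcal F\otimes\Omega_Z^d)=0\qquad(i>0).$$

*Proof.* Enlarge $F$ so that $\zeta_{2p}\in F$ and $v(\varpi^{d+2})<1$. Take $j=d$ and $?=!$, so that $\Omega^d_!=\Omega^d_Z$.

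Let $\mathcal I$ be the extension by zero of $\mathcal O^+/p$ from $V^*\setminus\partial$ to $V^*$. By the formula for stalks of direct images [Hu, Prop. 2.6.1], we have $R\pi_*(\jmath_!\mathcal O^+/p)=\mathcal I$. Hence
$$R\Gamma(V,\mathcal K^+)\otimes^L\mathbb Z/p=\bigoplus_JR\Gamma(V^*_{\text{ét}},\mathcal I).\tag{4.2}$$

Noether normalization gives a finite map from $V^*$ to a polydisc. View this polydisc as the rational subset $\{|T_i-1|\le|p|\}$ of the $d$-dimensional torus. Adjoin all $p$-power roots of unity and of the $T_i$. This gives a pro-finite-étale cover $\tilde V\to V^*$ with group $\Gamma\cong\mathbb Z_p^d\rtimes\mathbb Z_p$, which has cohomological dimension $d+1$.

The diamond $\tilde V$ is finite over an affinoid perfectoid space. It is therefore affinoid perfectoid, because integral algebras over perfectoid rings have a universal perfectoidization [BS, Thm. 10.11]. The preimage $\tilde\partial$ of $\partial$ is affinoid perfectoid too, and $\mathcal O^+(\tilde V)\to\mathcal O^+(\tilde\partial)$ is almost surjective [BS, Thm. 7.4, Rem. 7.5].

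The sheaf $\mathcal O^+/p$ is compatible with pullback to $\tilde V$ and $\tilde\partial$, as one sees on stalks. On an affinoid perfectoid $\operatorname{Spa}(R,R^+)$ its cohomology is almost $R^+/p$, in degree zero. Thus $H^q(\tilde V,\mathcal I)$ is almost zero for $q>0$, and in particular is killed by $\varpi$.

Étale cohomology commutes with the limit defining $\tilde V$ [S4, Prop. 14.9]. So the Hochschild–Serre spectral sequence shows that $\varpi^{d+2}$ kills $H^q(V^*,\mathcal I)$ for $q>d+1$.

For such $q$ put $E=H^q(V,\mathcal K^+)$. By (4.2), $\varpi^{d+2}E\subset pE$. So the derived complete module $\varpi^{d+2}E$ is $\varpi$-divisible, hence zero. Therefore $\mathbb H^q=0$ for $q>d+1$, where we take $V'=\emptyset$.

By (4.1), $H^i$ injects into $H^{i+2}$ for every $i\ge1$. These groups vanish for large $i$, so they vanish for all $i\ge1$. ∎

### 4.2. Correspondences

Let $g_1,g_2:(Z',D')\to(Z,D)$ be admissible. Let $\mathcal L$ be a line bundle on $Z$ with a lattice, and let $\phi:g_2^*\mathcal L\to g_1^*\mathcal L$ be an isomorphism. Call an open $V\subset Z$ *stable* if $g_1^{-1}V\subset g_2^{-1}V$.

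For stable $V'\subset V$, define an operator $U$ on cohomology with coefficients in $\mathcal L\otimes\Omega^j_?$ as the composite
$$H^i(V,V')\xrightarrow{g_2^*}H^i(g_1^{-1}V,\ g_1^{-1}V\cap g_2^{-1}V')\xrightarrow{\phi}H^i(g_1^{-1}V,\ g_1^{-1}V')\xrightarrow{\mathrm{Tr}}H^i(V,V').\tag{4.3}$$
The support of the second group is $\Sigma=g_1^{-1}(V\setminus V')\cap g_2^{-1}(V\setminus V')$.

**Proposition 4.3.** *Let $V'\subset V$ be stable and quasi-compact, and let $b\in F^\times$. Suppose that $|\phi|\le|b|$ at every point of $\Sigma$, with respect to the lattices. If $a\in F^\times$ and $v(a)<v(b)$, then $U-a$ is bijective on $H^i(V,V';\mathcal L\otimes\Omega^j_?)$ for all $i$, $j$ and $?$.*

*Proof.* **A trace on $\mathcal K$.** Let $\Lambda'$ be the analogue of $\Lambda$ on $Z'$. The finite étale trace over $Z\setminus D$ gives a map $Rg_{1*}\Lambda'\to\Lambda$. So we have maps
$$\mathcal L^+\otimes\Lambda\xleftarrow{\ \mathrm{tr}\ }\mathcal L^+\otimes Rg_{1*}\Lambda'\xrightarrow{\ \iota\ }Rg_{1*}(g_1^*\mathcal L^+\otimes\Lambda').$$
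The primitive comparison theorem says that, over $\mathbb C_p$, proper direct image of constructible $\mathbb F_p$-sheaves almost commutes with $-\otimes\mathcal O^+/p$ [S2, Thm. 3.13]. By dévissage and passage to filtered colimits, $\iota$ is an almost isomorphism over $\mathbb C_p$.

So the cone of $\iota$, which lies in degrees $\ge0$, has cohomology sheaves killed by $\varpi$. After completing and applying $H^q(V,V';-)$, the map $\iota$ has kernel and cokernel killed by $\varpi^{q+1}$. The same holds on every open, so inverting $p$ gives a map
$$\mathrm{tr}\circ\iota^{-1}:Rg_{1*}\mathcal K(g_1^*\mathcal L)\to\mathcal K(\mathcal L).$$

By admissibility and Proposition 4.1, the source has two cohomology sheaves, both equal to $g_{1*}(g_1^*\mathcal L\otimes\Omega^j_?)$. On them our map is the usual trace. Over $Z\setminus D$ this is clear, since étale locally both maps are the sum over the sheets. It follows everywhere because the target is a vector bundle.

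Thus (4.3) also defines an operator $U$ on $\mathbb H^q$, and the sequence (4.1) is $U$-equivariant.

**Integrality.** Put $E=H^q(V,V';\mathcal K^+(\mathcal L^+))$. It is derived $p$-complete, and $E[1/p]=\mathbb H^q$. The pullback in (4.3) is defined on the integral complexes. So is $b^{-1}\phi$: the locus $|\phi|\le|b|$ is an open neighbourhood of $\Sigma$, and we may restrict to it by excision. Finally, $\varpi^{2q+2}\iota^{-1}$ is defined on the integral cohomology groups.

Hence $U=b\varpi^{-2q-2}U'$, where $U'$ comes from an endomorphism of $E$.

Fix $q_0$ and enlarge $F$ so that $(2q_0+2)v(\varpi)<v(b)-v(a)$. For $q\le q_0$ we get $U-a=-a(1-\varpi U'')$ with $U''\in\operatorname{End}(E)$. The kernel and cokernel of $1-\varpi U''$ are derived complete and $\varpi$-divisible, hence zero. So $U-a$ is bijective on $\mathbb H^q$ for $q\le q_0$.

The five lemma applied to (4.1), with induction on $i$, shows that $U-a$ is bijective on $H^i$ for $i+j\le q_0$. This conclusion descends along finite extensions of $F$, and $q_0$ was arbitrary. ∎

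## 5. Families: proof of Theorem B(1) and B(2)

From now on $G_{\mathbb Q_p}$ is quasi-split. Put
$$Y=B_M^c\backslash\mathcal M,\qquad\mathcal T=N_M\backslash\mathcal M,\qquad\mathcal B=B\backslash G.$$
Then $\mathcal T\to Y$ is a $T^c$-torsor, and $\mathcal L_\lambda$ is the sheaf of functions on $\mathcal T$ with $s(\tau z)=\lambda(\tau)s(z)$. We write $D$ also for its preimage in $Y$. The maps $[g]$ induce admissible maps between the spaces $Y$.

By (H) there is an equivariant map $Y_\infty\to\mathcal B$, and $\mathcal T_\infty$ is the pullback of $N\backslash G^c$. A $K_p$-stable open $\Omega\subset\mathcal B$ thus gives an open $Y(\Omega)\subset Y$.

Likewise, consider a reduction of $N\backslash G^c$ over $\Omega$ to an open subgroup of $T^c$. If it is stable under $K_p$ and Galois, it descends to an open of $\mathcal T$. This open is an étale torsor over $Y(\Omega)$: its geometric fibres are single orbits, and a smooth surjection has sections étale locally.

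### 5.1. The sheaves

Near the identity, $\chi=\exp\circ\,d\chi\circ\log$. So for large $n$ the character $\chi$ extends uniquely to an analytic character of $\Theta=T^{0,c}\,\mathbf T^c_n$.

The open $\Theta\bar{\mathbf N}_0\subset N\backslash G^c$ is stable under $K(n)$. Indeed, $T^0$ normalizes $\bar{\mathbf N}_0$, and $\mathbf G_n=\mathbf N_n\mathbf T_n\bar{\mathbf N}_n$ is normal in $\mathbf G_0$. It is Galois stable because $\zeta_{p^n}\in F$. So it gives a $\Theta$-torsor $\mathcal T_0$ over $Y_0=Y(\bar{\mathbf N}_0)$.

Let $\mathcal L_{\chi^{-1}}$ be the sheaf of functions on $\mathcal T_0\times\mathcal U$ with $s(\tau z)=\chi(\tau)^{-1}s(z)$ for $\tau\in\Theta$. By étale descent it is a line bundle on $Y_0\times\mathcal U$. Define
$$\omega^\chi=\mathcal L_{\chi^{-1}}\otimes f^*\Omega^d_X(\log D).$$
This commutes with base change in $\mathcal U$. Since $f^*\Omega_X^d(\log D)=\mathcal L_{-2\rho_{nc}}$, its fibre at an algebraic weight $\nu$ is $\omega^\nu$. Increasing $n$ replaces $\omega^\chi$ by its pullback.

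### 5.2. Hecke operators

Prime-to-$p$ correspondences preserve $\mathcal T_0$ by (H). They act on $M_\chi$ and $S_\chi$ by pullback and trace.

For $t\in T^+$, let $g_1=[1]$ and $g_2=[t]$ be the two maps from level $K(n)\cap tK(n)t^{-1}$. We have $t^{-1}\bar{\mathbf N}_0t\subset\bar{\mathbf N}_0$. So $Y_0$ is stable, and $z\mapsto t^{-1}\cdot zt$ is an isomorphism of $\Theta$-torsors $g_1^*\mathcal T_0\to g_2^*\mathcal T_0$ over $g_1^{-1}Y_0$.

Define $U_t$ as pullback by $g_2$, followed by this isomorphism and the trace of $g_1$. In algebraic weight $\nu$,
$$U_t=\nu(t)\,[K(n)tK(n)].\tag{5.1}$$

The big cell decomposition is defined over $\mathbb Q_p$. Hence $K(n)=N(n)T^0\bar N(n)$, where $N(n)=N\cap K(n)$ and $\bar N(n)=\bar N\cap K(n)$. So away from $D$, the operator $U_t$ is the sum of the normalized translates by $ut$, for $u\in N(n)/tN(n)t^{-1}$. This formula gives $U_tU_{t'}=U_{tt'}$, and shows that $U_t$ commutes with the prime-to-$p$ operators.

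Call a bounded map $E\to E'$ of Banach $A$-modules *compact* if, for every $m$, the image of the unit ball in $E'/p^mE'^{\circ}$ is a finitely generated $A^\circ$-module. Here $E'^\circ$ is the unit ball of $E'$. For projective Banach modules this is the usual notion. Since $A^\circ$ is noetherian, compactness is unchanged on replacing $E'$ by a closed submodule containing the image.

Let $t\in T^{++}$. For small $\epsilon>0$ we have $t^{-1}\bar{\mathbf N}_0t\subset\bar{\mathbf N}_\epsilon$. So $U_t$ factors continuously through restriction to $Y(\bar{\mathbf N}_\epsilon)$.

Let $\Omega''\subset\mathcal B$ be the quasi-compact open of points that do not specialize to the origin. Then $Y(\Omega'')$ is disjoint from $Y(\bar{\mathbf N}_\epsilon)$, and $Y(\Omega'')\cup Y_0=Y$. So, in the Berkovich space of the proper variety $Y$, the compact set $Y(\bar{\mathbf N}_\epsilon)$ lies in the interior of $Y_0$. It is therefore covered by finitely many affinoids $V_a'$ with $V'_a\Subset V_a\subset Y_0$, where $V_a$ is affinoid.

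Restriction of sections of a coherent sheaf from $V_a\times\mathcal U$ to $V'_a\times\mathcal U$ is compact. Hence $U_t$ is compact. This proves B(1).

### 5.3. Vanishing and projectivity

Let $\bar U_P$ be the unipotent group opposite to $U_P$. The inclusion $\bar U_P\subset U_P\backslash G^c$ gives a section $\sigma$ of $\mathcal M_\infty$ over the preimage of $X_0$. Choose $r\ge n$ so large that $\chi\equiv1\pmod p$ on $\mathbf T_r^c$.

By Lemma 2.1 there is a finite level $X'$ where the preimage $X'_0$ of $X_0$ has a finite affinoid cover $(V_a)$, with sections $\sigma_a\in\mathcal M(V_a)$ that lie in $\mathbf M^c_r\sigma$. After refining the cone decomposition and the cover, we may assume that $X'$ is smooth, that $X'\to X$ is admissible, and that $\Omega^d_{X'}$ is trivial on each $V_a$.

Let $Y_0'$ be the preimage of $Y_0$ at this level. Let $\mathcal F$ be the direct image of $\mathcal L_{\chi^{-1}}$ under $Y'_0\times\mathcal U\to X'_0$, and put $\mathbf D=\bar{\mathbf N}_0\cap M$. The map $\bar n\mapsto\bar n\sigma_a$ identifies $V_a\times\mathbf D$ with the part of $Y_0'$ over $V_a$, and trivializes $\mathcal T_0$ there. So $s\mapsto s_a$, where $s_a(\bar n)=s(\bar n\sigma_a)$, is an isomorphism
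$$\mathcal F|_{V_a}\cong\mathcal O_{V_a}\hat\otimes A\hat\otimes\mathcal O(\mathbf D).$$

On overlaps, $\sigma_a=m\sigma_b$ with $m\in\mathbf M^c_r$. Write $\bar nm=u\tau\bar n'$ with $u\in N_M$, $\tau\in\mathbf T^c_r$ and $\bar n'\equiv\bar n\pmod{p^r}$. Then
$$s_a(\bar n)=\chi(\tau)^{-1}s_b(\bar n').$$
These transition maps preserve the evident lattices and are the identity modulo $p$. So $\mathcal F$ is a Banach bundle with a lattice that is trivial modulo $p$.

Theorem A applies to $X_0'$. Take for the $\xi_i$ a basis of the integral anticanonical sections of $\mathrm{Fl}$, with $\xi_0$ the extremal weight vector whose non-vanishing locus is the big cell. Theorem 4.2 now gives
$$H^i(Y'_0\times\mathcal U,\omega^\chi(-D'))=H^i(X'_0,\mathcal F\otimes\Omega^d_{X'})=0\qquad(i>0).$$

These groups are computed by the alternating Čech complex of $(V_a)$. It is a bounded complex of orthonormalizable Banach $A$-modules, exact in positive degrees. A continuous surjection onto a projective Banach module splits. By descending induction the complex splits, so its $H^0$ is projective and commutes with base change.

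Pullback and normalized trace exhibit the cohomology at level $K(n)$ as a direct summand of the cohomology at the deeper level, compatibly with base change. This proves B(2). ∎

## 6. Slopes: proof of Theorem C

Let $K_p$ be as in Theorem C. Call $I\subset W$ *closed* if it is closed under going down in the Bruhat order. Let $\mathcal B_I$ be the closed $\mathcal O_F$-subscheme of $\mathcal B$ formed by the cells $B\backslash BwB$ with $w\in I$. For small rational $\epsilon>0$, put
$$[I]_\epsilon=\mathcal B_I\cdot\mathbf G_\epsilon=\mathcal B_I\cdot\bar{\mathbf N}_\epsilon$$
inside the generic fibre.

This set is open and quasi-compact, because the action map $\mathcal B_I\times G\to\mathcal B$ is flat. It is stable under $K_p\subset\mathbf B_0\mathbf G_\epsilon$. It is mapped into itself by $T^+$, by the second expression.

The union $]I[\,=\bigcup_\epsilon[I]_\epsilon$ is the tube of the special fibre of $\mathcal B_I$. That is, it consists of the points whose rank one generization specializes into $\mathcal B_I$. Indeed, points of the special fibre lift within their cell, and two points with the same reduction differ by an element of some $\mathbf G_\epsilon$. Put $Y_I=Y(]I[)$.

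**Theorem 6.1.** *Let $w\in I$, with $I$ and $I'=I\setminus\{w\}$ closed. Let $\lambda\in X^*(T^c)$ and $t\in T^{++}$, and put*
$$h_w(\lambda)=w^{-1}(\lambda+w_{0,M}\rho)+\rho.$$
*If $v(a)<v(h_w(\lambda)(t))$, then $[K_ptK_p]-a$ is bijective on $H^*(Y_I,Y_{I'};\mathcal L_\lambda)$ and on $H^*(Y_I,Y_{I'};\mathcal L_\lambda(-D))$.*

*Proof.* Fix $a$ and $t$, and write $\langle\lambda\rangle=v((w^{-1}\lambda)(t))$. Call a Hecke-equivariant bundle $\mathcal G$ *good* if $[K_ptK_p]-a$ is bijective on $H^*(Y_I,Y_{I'};-)$ for both $\mathcal G$ and $\mathcal G(-D)$. If two terms of an equivariant short exact sequence are good, so is the third.

**Step 1. If $\langle\lambda\rangle>v(a)$, then $\mathcal L_\lambda\otimes\Omega^j_Y(\log D)$ is good for every $j$.**

The reduction $\mathbf N_0\backslash\mathbf G_0^c$ of $N\backslash G^c$ gives a lattice in $\mathcal L_\lambda$. Its norm is pulled back from the integral norm $\|\cdot\|$ on the corresponding line bundle over $\mathcal B$.

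Let $\dot w\in G(\mathcal O_F)$ represent $w$. The chart $B\backslash B\bar N\dot w$ contains the cell of $w$. It is the non-vanishing locus of an integral section $\xi$ of an ample line bundle. On this chart, the bundle of weight $\lambda$ has the generator $e$ with $e(\bar n\dot w)=1$. Right translation by $t$ multiplies $e$ by $(w^{-1}\lambda)(t)$.

For some $c$, both $e\,\xi^c$ and $e^{-1}\xi^c$ extend to integral sections over $\mathcal B$. Suppose that $x$ and $xt$ both satisfy $\|\xi\|\ge|p|^\epsilon$. Then the translation isomorphism $\phi$ satisfies
$$|\phi|(x)=|(w^{-1}\lambda)(t)|\,\frac{\|e\|(x)}{\|e\|(xt)}\le|p|^{\langle\lambda\rangle-2c\epsilon}.\tag{6.1}$$

Take $\epsilon$ with $\langle\lambda\rangle-2c\epsilon>v(a)$. The set $\mathcal B_I\cap\{\|\xi\|\le|p|^\epsilon\}$ is quasi-compact and contained in $]I'[$. So it lies in $[I']_{\epsilon'}$ for some $\epsilon'<\epsilon$. Put
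$$\Omega'=[I']_{\epsilon'},\qquad\Omega=[I]_\epsilon\cup\Omega'.$$
A point of $\Omega\setminus\Omega'$ has the form $x_0g$, with $x_0\in\mathcal B_I\setminus\Omega'$ and $g\in\mathbf G_\epsilon$. We have $\|\xi\|>|p|^\epsilon$ at $x_0$, and hence also at $x_0g$.

So (6.1) holds on the set $\Sigma$ attached to the stable pair $(Y(\Omega),Y(\Omega'))$. By Proposition 4.3, $[K_ptK_p]-a$ is bijective on the cohomology of this pair with coefficients in $\mathcal L_\lambda\otimes\Omega^j_?$.

Letting $\epsilon\to0$, we can choose an increasing sequence of such pairs with union $(Y_I,Y_{I'})$. Bijectivity passes to the union by the Milnor exact sequence.

**Step 2. Choosing the degree $j$.**

Consider the sequence
$$0\to f^*\Omega^1_X(\log D)\to\Omega^1_Y(\log D)\to\Omega^1_{Y/X}\to0.$$
Its outer terms are attached to the $B_M$-representations $\mathfrak g/\mathfrak p$ and $(\mathfrak m/\mathfrak b_M)^\vee$. So $\Omega^1_Y(\log D)$ has a Hecke-equivariant filtration with graded pieces $\mathcal L_\gamma$, where $\gamma$ runs over
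$$\Psi=\{\text{positive roots of }M\}\cup\{-\alpha:\alpha\text{ a root in }U_P\}.$$
The set $\Psi$ contains exactly one root from each pair $\pm\alpha$, and its sum is $-2w_{0,M}\rho$.

Let $\Psi_w=\{\gamma\in\Psi:w^{-1}\gamma<0\}$. Let $j$ be its cardinality and $\delta$ its sum. The positive elements of $w^{-1}\Psi$ have sum $2\rho+w^{-1}\delta$. Hence $2\rho+2w^{-1}\delta=-2w^{-1}w_{0,M}\rho$, which says that
$$w^{-1}(\lambda-\delta)=h_w(\lambda).$$
So we must show that $\mathcal L_\lambda$ is good whenever $\langle\lambda-\delta\rangle>v(a)$.

Put $m=\min_{\alpha>0}v(\alpha(t))>0$. We argue by induction on the least $k\ge0$ with $\langle\lambda\rangle+km>v(a)$. The case $k=0$ is Step 1 for forms of degree zero.

Let $k>0$. By Step 1, $\mathcal L_{\lambda-\delta}\otimes\Omega^j_Y(\log D)$ is good. Its graded pieces are the $\mathcal L_{\lambda_J}$, where
$$\lambda_J=\lambda-\delta+\sum_{\gamma\in J}\gamma,\qquad J\subset\Psi,\quad|J|=j.$$
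For $J=\Psi_w$ we get $\mathcal L_\lambda$. For any other $J$ we have $\langle\lambda_J\rangle\ge\langle\lambda\rangle+m$, because $\langle\gamma\rangle\le-m$ on $\Psi_w$ and $\langle\gamma\rangle\ge m$ on $\Psi\setminus\Psi_w$. These other pieces are good by induction. Hence $\mathcal L_\lambda$ is good. ∎

*Proof of Theorem C.* Put $\lambda=w_{0,M}\kappa$, so that $Rf_*\mathcal L_\lambda=\mathcal V_\kappa$. The preimage of $(X_{\le w},X_{<w})$ in $Y$ is a pair $(Y_I,Y_{I'})$, where $I,I'$ are closed and $I\setminus I'=W_Mw$. We pass from $I'$ to $I$ through closed sets by adding the elements $uw$, for $u\in W_M$, in order of length.

The weight $\beta=w_{0,M}(\kappa+\rho)$ is $M$-antidominant. So $u^{-1}\beta-\beta$ is a sum of positive roots of $M$. Since $w\in{}^MW$,
$$h_{uw}(\lambda)-h_w(\lambda)=w^{-1}(u^{-1}\beta-\beta)$$
is a sum of positive roots. Thus Theorem 6.1 applies at every step. The long exact sequences of triples give the asserted bijectivity.

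The groups $H^i_w(K^p,\kappa)^{+,fs}$ of [BP1, §5.4] and their cuspidal variants are the finite slope parts of the groups in Theorem C. So every character $\theta$ of $T^+$ occurring in them satisfies
$$v(\theta(t))\ge v\big((w^{-1}w_{0,M}(\kappa+\rho)+\rho)(t)\big)$$
for $t\in T^{++}$. For $t\in T^+$, apply this to $t^kt_0$ with $t_0\in T^{++}$, and let $k\to\infty$. This is the $+$ case of the conjecture.

For the $-$ case, use the duality theorem of [BP1, §1.2]. It pairs the $-$ groups of weight $\kappa$ with the $+$ groups of weight $\kappa^\vee=-2\rho_{nc}-w_{0,M}\kappa$. It exchanges cuspidal with non-cuspidal cohomology, and $t$ with $t^{-1}$. Since $w_{0,M}(\kappa^\vee+\rho)=-(\kappa+\rho)$, we obtain
$$v(\theta(t))\ge v\big((w^{-1}(\kappa+\rho)-\rho)(t)\big)\qquad(t^{-1}\in T^+).$$
This is the $-$ case. ∎

## 7. Classicality and the eigenvariety

### 7.1. Proof of Theorem B(3)

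Take $K_p=K(n)$ and $\lambda=-\nu-2\rho_{nc}$. Let $\mathcal G$ be $\omega^\nu$ or $\omega^\nu(-D)$, and normalize the Hecke operators by (5.1). Replacing $t$ by $t^kt_0$, with $t_0\in T^{++}$ and $k$ large, we may assume that the elements $t$ in the hypothesis lie in $T^{++}$.

Since $\lambda+w_{0,M}\rho=-\nu-\rho$, the bound of Theorem 6.1 for $U_t$ is given by the weight
$$\nu+h_w(\lambda)=(\nu+\rho)-w^{-1}(\nu+\rho).$$
For $w\ne1$, choose a simple root $\alpha$ with $s_\alpha\le w^{-1}$. As $\nu+\rho$ is dominant, this weight exceeds $(\langle\nu,\alpha^\vee\rangle+1)\alpha$ by a sum of positive roots.

So, for closed sets $I$ and $I'=I\setminus\{w\}$, there is $t$ such that $U_t-\theta(t)$ is bijective on $H^*(Y_I,Y_{I'};\mathcal G)$. By the exact sequence of the pair, the restriction $H^0(Y_I,\mathcal G)\to H^0(Y_{I'},\mathcal G)$ is bijective on generalized $\theta(t)$-eigenspaces of $U_t$. All the $U_{t'}$ commute on these spaces, so it is bijective on generalized $\theta$-eigenspaces.

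Removing the elements $w\ne1$ one at a time, we find that the composite
$$H^0(Y,\mathcal G)\to H^0(Y_0,\mathcal G)\to H^0(Y_{\{1\}},\mathcal G)$$
is bijective on generalized $\theta$-eigenspaces. The second map is injective on them, because $U_{t_0}$ factors through it and $\theta(t_0)\ne0$. Hence the first map is bijective on them. ∎

### 7.2. Proof of Theorem B(4)

Fix $t_0\in T^{++}$. For an affinoid open $\mathcal U\subset\mathcal W$, parts (1) and (2) give a projective Banach module with a commutative Hecke action and a compact operator $U_{t_0}$.

The eigenvariety construction [Bu, §5; Ch, §6] then gives a space $\mathcal E_{\mathcal U}$ with the following properties. Its points are the finite slope eigensystems in the fibres of $S_\chi$, which by (2) are the spaces of cusp forms of the individual weights. It is equidimensional of dimension $\dim\mathcal W$. The image of each irreducible component is Zariski open in a component of $\mathcal U$.

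The space $\mathcal E_{\mathcal U}$ does not depend on $n$. Given $n'>n$, choose a power $s$ of $t_0$ with $sN(n)s^{-1}\subset N(n')$ and $s^{-1}\bar N(n)s\subset\bar N(n')$. The correspondences $[K(n')sK(n)]$ and $[K(n)sK(n')]$, normalized as in §5.2, give maps in both directions between the modules at the two levels.

By the coset formula of §5.2, these maps are Hecke-equivariant and both composites are $U_{s^2}$. They therefore identify the generalized eigenspaces of $U_{t_0}$ for nonzero eigenvalues at every weight. So the two Fredholm determinants agree, and the maps identify the finite slope summands with their Hecke actions. Hence the $\mathcal E_{\mathcal U}$ glue over $\mathbb C_p$ to a space $\mathcal E$.

It remains to prove density. Algebraic weights meet every component of $\mathcal W$, since every character of a finite subgroup of a torus extends to an algebraic character.

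Let $\nu_0$ be algebraic and let $k\ge1$ be sufficiently divisible. The weights $\nu_0+k\nu'$, with $\nu'$ dominant and as far from the walls as we wish, lie in a given small polydisc around $\nu_0$ and are Zariski dense in it. This is seen in the coordinates $\chi\mapsto d\chi$. In particular, every irreducible component of $\mathcal E$ contains a point $x$ of some algebraic weight $\nu_0$.

By construction, $x$ has an affinoid neighbourhood that is finite over a small polydisc around $\nu_0$, and each of whose irreducible components surjects onto that polydisc. The slope of $U_{t_0}$ is bounded on this neighbourhood. By (3), all its points above $\nu_0+k\nu'$ are classical once $\nu'$ is far enough from the walls. These points are Zariski dense in the neighbourhood, so the classical points are Zariski dense in $\mathcal E$. ∎
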